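\documentclass[11pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The Peres--Schlag bound is optimal for\\ unions of lacunary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Consider runners, possibly infinitely many, whose speeds form a union of $M$ lacunary sequences of a fixed ratio $\rho>1$. Peres and Schlag proved that at some time they are all at distance at least of order $1/(M\log M)$ from their starting point, and it has been open whether the logarithm is needed. We prove that it is, and that the best possible distance is asymptotic to $\log\rho/(2eM\log M)$. The proof rests on an exact reduction: in this problem, runners with distinct integer speeds and a common starting point can imitate runners with repeated real speeds and arbitrary starting points. A logarithmic loss already occurs with $M^{1+\eta}$ runners, for any fixed $\eta>0$.
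\end{abstract}

\section{Introduction}

We write $\|x\|$ for the distance between $x$ and $\mathbb{Z}$, and $\log$ for the natural logarithm. The \emph{loneliness} of a set $V$ of positive integers is
\[
\kappa(V)=\sup_{t\in\mathbb{R}}\ \inf_{v\in V}\|tv\|\,.
\]
The lonely runner conjecture of Wills~\cite{Wills} and Cusick~\cite{Cusick} predicts that $\kappa(V)\ge 1/(k+1)$ when $V$ has $k$ elements, while the union bound gives $1/(2k)$. Rosenfeld settled the case $k=7$~\cite{Rosenfeld8}, and refinements of his method now reach $k=14$~\cite{Rosenfeld9,Trak,ST,Allikvere}. The earlier history is covered in~\cite{Survey}.

One line of work that applies to every $k$ concerns speeds that grow quickly~\cite{BarajasSerra,Dubickas11,Czerwinski,Rosenfeld8}. There the loneliness is bounded in terms of the number of speeds \emph{of comparable size}, and the total number of runners can even be infinite. We say that a list of positive reals is \emph{$(M,\rho)$-lacunary} if every interval $[x,\rho x)$ contains at most $M$ of its terms, counted with multiplicity. For a nondecreasing list this means that $v_{i+M}\ge\rho v_i$ for all $i$, or equivalently that the list is a union of $M$ sequences in which consecutive terms have ratio at least $\rho$. For $M\ge1$ and $\rho>1$, let
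\[
\delta(M,\rho)=\inf\{\kappa(V): V \text{ is an $(M,\rho)$-lacunary set of positive integers}\}\,.
\]

The study of this quantity is usually traced to Erd\H{o}s~\cite{Erdos}, who asked whether every lacunary sequence has an irrational dilate that is not dense modulo $1$. Pollington~\cite{Pollington} and de Mathan~\cite{Mathan} gave positive answers, and their bounds were improved in~\cite{Katznelson,AM,Dubickas06}. Using the Lov\'asz local lemma, Peres and Schlag~\cite[Theorem 3.1]{PS} then showed that $\delta(M,2)\ge c/(M\log M)$ for an absolute constant $c>0$. Rosenfeld and Shen~\cite{RS} obtained
\[
\kappa(V)\ge\frac{1}{(3e+o(1))M\log_2M}
\]
for sets with at most $M$ elements in each dyadic interval. This is the input for the lacunary case of the conjecture in~\cite[Section 8]{Rosenfeld8}. In the other direction, the set $\{1,\ldots,M\}$ gives $\delta(M,2)\le 1/(M+1)$. The gap left by Peres and Schlag is recorded as an open problem in~\cite{RS}.

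\begin{question}\label{q:log}
Is there a constant $c>0$ such that $\kappa(V)\ge c/M$ whenever $V$ has at most $M$ elements in each dyadic interval?
\end{question}

We show that the answer is no, and we determine $\delta(M,\rho)$ asymptotically.

\begin{theorem}\label{thm:main}
For every fixed $\rho>1$, as $M\to\infty$,
\[
\delta(M,\rho)=\left(1+O\left(\frac{1}{\sqrt{\log M}}\right)\right)\frac{\log\rho}{2e\,M\log M}\,.
\]
\end{theorem}

So the logarithm, the factor $e$ from the local lemma and the factor $2$ from the union bound are all necessary. This gives the asymptotically optimal form of the criterion used in~\cite{Rosenfeld8}, and of the answer to Erd\H{o}s's question for unions of lacunary sequences.

\begin{corollary}\label{cor:main}
\begin{enumerate}[label=(\roman*)]
\item Let $M(k)$ be the largest $M$ such that $\kappa(V)\ge1/(k+1)$ for every set $V$ of positive integers with at most $M$ elements in each interval $[2^j,2^{j+1})$. Then $M(k)\sim k/(2e\log_2k)$.
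\item Fix $\rho>1$. For every $(M,\rho)$-lacunary set $V$ of positive integers, there is an irrational $t$ such that $tV$ modulo $1$ misses an arc of length $(1-o(1))\log\rho/(eM\log M)$. There is such a set $V$ for which, for every irrational $t$, the set $tV$ meets all arcs of length $(1+o(1))\log\rho/(eM\log M)$.
\end{enumerate}
\end{corollary}

Our proof goes through a problem that looks much more permissive. A \emph{runner} is a pair $(a,s)$ of a real speed $a>0$ and a starting position $s\in\mathbb{R}$. A \emph{cover of width $\delta$} is a finite list of runners $(a_i,s_i)$ such that for every real $x$, there is an $i$ with $\|a_ix+s_i\|\le\delta$. Speeds may be repeated. Let $\delta^*(M,\rho)$ be the infimum of the widths of covers whose list of speeds is $(M,\rho)$-lacunary.

In the lonely runner conjecture the common starting point is essential. The version with arbitrary starting positions and distinct speeds, stated in~\cite{BHS}, is false~\cite{BCS}. For lacunary speeds it turns out to make no difference.

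\begin{theorem}\label{thm:transfer}
For all $M\ge1$ and $\rho>1$, we have $\delta(M,\rho)=\delta^*(M,\rho)$. Moreover, there is an $(M,\rho)$-lacunary set $V$ of positive integers such that $\kappa(V)=\delta(M,\rho)$ and, for every irrational $t$ and every real $y$,
\[
\liminf_{v\in V,\ v\to\infty}\|tv-y\|\le\delta(M,\rho)\,.
\]
\end{theorem}

The lower bound in Theorem~\ref{thm:main} is the argument of Peres and Schlag with the constants tracked (Section~\ref{sec:lower}). The upper bound is the new part. We prove Theorem~\ref{thm:transfer} in Section~\ref{sec:transfer}, construct a cover in Section~\ref{sec:cover}, and conclude in Section~\ref{sec:proof}.

Section~\ref{sec:ratios} treats ratios close to $1$ and very large ratios. Section~\ref{sec:finite} shows that $k$ runners already cause a loss of order $\log(k/M)$ when $2M\le k\le M^2$. We do not settle the lonely runner conjecture for any new $k$, nor do we determine the order of $\delta(1,1+\varepsilon)$, which is the case of a single lacunary sequence.

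\section{Lower bound on the width of a cover}\label{sec:lower}

We write $|E|$ for the Lebesgue measure of a set of reals $E$, and also for the size of a finite set. Let $(a,s)$ be a runner and let $J$ be an interval of length at least $1/(\eta a)$, where $\eta>0$. Since $J$ is contained in a union of $\lceil a|J|\rceil\le(1+\eta)a|J|$ periods of the runner, we have for all $\delta>0$,
\begin{equation}\label{eq:period}
\bigl|\{x\in J:\|ax+s\|<\delta\}\bigr|\le2\delta(1+\eta)|J|\,.
\end{equation}
The next lemma follows~\cite{PS}, with a finer rounding to dyadic intervals.

\begin{lemma}\label{lem:local}
Let $\delta,\eta\in(0,1)$, let $h\ge2$ be an integer, and let $(a_i,s_i)_{1\le i\le n}$ be runners with $a_1\le\cdots\le a_n$. Suppose that
\[
2e(1+\eta)^2\delta h\le1\qquad\text{and}\qquad a_{i+h}\ge\frac{2a_i}{\eta^2\delta}\quad\text{for } 1\le i\le n-h\,.
\]
Then there is a real $x$ such that $\|a_ix+s_i\|\ge\delta$ for all $i$.
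\end{lemma}
\begin{proof}
Let $\ell_i$ be the largest number of the form $2^u$, $u\in\mathbb{Z}$, that is at most $\eta\delta/a_i$. Let $B_i$ be the union of the intervals $[u\ell_i,(u+1)\ell_i)$, $u\in\mathbb{Z}$, that contain a point $x$ with $\|a_ix+s_i\|<\delta$. Every $x\in B_i$ satisfies $\|a_ix+s_i\|<(1+\eta)\delta$. Choose a power of two $\ell\ge1/(\eta a_1)$. Set $G_i=[0,\ell)$ for $i\le0$, and $G_i=G_{i-1}\setminus B_i$ for $1\le i\le n$. It suffices to show that $|G_n|>0$.

If $i>h$, then $G_{i-h}$ is a disjoint union of intervals of length
\[
\ell_{i-h}\ge\frac{\eta\delta}{2a_{i-h}}\ge\frac1{\eta a_i}\,.
\]
If $1\le i\le h$, it is one interval of length $\ell\ge1/(\eta a_i)$. In both cases \eqref{eq:period} gives
\[
|G_{i-1}|-|G_i|\le|G_{i-h}\cap B_i|\le2(1+\eta)^2\delta\,|G_{i-h}|\le\frac{|G_{i-h}|}{eh}\,.
\]
We now prove by induction that $|G_i|\ge(1-1/h)|G_{i-1}|$. This is clear for $i\le0$. If it holds for all indices smaller than $i$, then
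\[
|G_{i-h}|\le(1-1/h)^{-(h-1)}|G_{i-1}|\le e|G_{i-1}|\,,
\]
and so $|G_{i-1}|-|G_i|\le|G_{i-1}|/h$.
\end{proof}

\section{Removing the starting positions}\label{sec:transfer}

At time $t$, a runner with speed $aX+j$ is at position $a(Xt)+jt$. This is the position at time $Xt$ of a runner with speed $a$ that starts from $jt$. It is common to view such speeds as a two-dimensional instance, see for example~\cite{GK}. What we use here is that lacunarity puts no limit on the number of runners. We can therefore include a group of runners for \emph{every} choice of the integers $j$, each group at its own scale. For any irrational $t$, one of the groups has almost the desired starting positions.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Write $\delta^*=\delta^*(M,\rho)$. Let $V$ be an $(M,\rho)$-lacunary set of positive integers, and let $\delta>\kappa(V)$. The open sets $\{t:\|tv\|<\delta\}$, $v\in V$, cover $[0,1]$, so finitely many of them do. By periodicity, the corresponding runners $(v,0)$ form a cover of width $\delta$. Hence $\delta(M,\rho)\ge\delta^*$.

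For the other inequality, fix for each integer $m\ge2$ an $(M,\rho)$-lacunary cover $(a_i,s_i)_{1\le i\le n}$ of width $\delta^*+1/m$, with $a_1\le\cdots\le a_n$. We omit the dependence on $m$ from the notation. Call a tuple $\mathbf{j}=(j_1,\ldots,j_n)$ of positive integers \emph{admissible} if $j_{i+1}\ge\rho(j_i+1)+1$ for all $i<n$.

By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large $X$ such that $\|a_iX\|\le1/m$ for all $i$. Given such an $X$ and an admissible $\mathbf{j}$, let $A_i$ be an integer nearest to $a_iX$, and define
\[
v_i=A_i+j_i\,,\qquad W(m,\mathbf{j})=\{v_1,\ldots,v_n\}\,.
\]
The $v_i$ are strictly increasing, since $|A_i-a_iX|\le1/2$ and $j_{i+1}>j_i+1$. Also, for $i\le n-M$,
\[
v_{i+M}\ge a_{i+M}X-1+j_{i+1}\ge\rho(a_iX+j_i+1)\ge\rho v_i\,.
\]
So $W(m,\mathbf{j})$ is $(M,\rho)$-lacunary, and its smallest element tends to infinity with $X$.

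There are countably many pairs $(m,\mathbf{j})$. List the corresponding groups $W(m,\mathbf{j})$, and insert after the $q$-th one an extra group consisting of a single multiple of $q$. Choose the numbers $X$ and these multiples one after the other, so that the smallest element of each group is at least $\rho$ times the largest element of the previous one. Let $V$ be the union of all groups. An interval $[x,\rho x)$ meets at most one group, so $V$ is $(M,\rho)$-lacunary.

Let $t$ be irrational and let $y$ be real. We may assume that $0<t<1$. Fix $m$. Every tail of the sequence $t,2t,3t,\ldots$ is dense modulo $1$, so there is an admissible $\mathbf{j}$ with $\|j_it-y-s_i\|\le1/m$ for all $i$. Let $X$ be the number chosen for the group $W(m,\mathbf{j})$. The definition of a cover, applied with $x=Xt$, gives an index $i$ such that $\|a_iXt+s_i\|\le\delta^*+1/m$. For this index,
\[
\|tv_i-y\|\le\|a_iXt+s_i\|+|A_i-a_iX|\,t+\|j_it-y-s_i\|\le\delta^*+\frac3m\,.
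\]
Different values of $m$ give elements of different groups, so $\liminf_{v\in V}\|tv-y\|\le\delta^*$.

If $t$ is rational, then $\|tv\|=0$ for some $v\in V$. Taking $y=0$ above, we obtain $\kappa(V)\le\delta^*$. Since $\delta^*\le\delta(M,\rho)\le\kappa(V)$, these three numbers are equal.
\end{proof}

\section{Finding a cover of small width}\label{sec:cover}

Starting positions allow us to replace a fast runner by slower ones, with no change in the total measure that they cover.

\begin{lemma}\label{lem:slow}
Let $a,\delta>0$, let $r$ be a positive integer, and let $K$ be an interval of length at most $2r\delta$. There are $r$ runners of speed $a/r$ such that, whenever $ax\in K+\mathbb{Z}$, one of them is within distance $\delta$ of $\mathbb{Z}$ at time $x$.
\end{lemma}
\begin{proof}
Let $c$ be the midpoint of $K$, and take the starting positions $-(c+u)/r$ for $0\le u<r$. If $|ax-c-z|\le r\delta$ with $z\in\mathbb{Z}$, then the runner with $u\equiv z\pmod r$ is within distance $\delta$ of $\mathbb{Z}$.
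\end{proof}

This already answers Question~\ref{q:log}. Let $M=2^I$ and $\delta=1/(2IM)$, and cut $[0,1]$ into $I$ equal parts. For $1\le i\le I$, cut the $i$-th part into $M/2^i$ intervals of length $2^{i+1}\delta$, and apply Lemma~\ref{lem:slow} to each of them with $a=1$ and $r=2^i$. The result is a cover with $M$ runners of each speed $2^{-i}$. By Theorem~\ref{thm:transfer}, $\delta(M,2)\le1/(2M\log_2M)$.

To gain the remaining factor $e$, we need small sets that no orbit of the map $x\mapsto bx$ can avoid. These are related to unavoidable sets of words~\cite{Mykkeltveit}, except that our sets change from one step to the next. The constant below matches Shearer's threshold for the local lemma~\cite{Shearer}. For chordal dependency graphs, this threshold is known to be attained by events determined by independent variables~\cite{HLLWX}. We give an explicit example in which the variables are digits. Here $\{x\}$ is the fractional part of $x$.

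\begin{lemma}\label{lem:digits}
Let $b\ge2$ and $m\ge1$ be integers. There are sets $F_0,\ldots,F_{b-1}\subseteq[0,1)$ such that
\begin{itemize}
\item each $F_i$ is a disjoint union of at most $b^{m+1}$ intervals, and $|F_i|\le e^{m^2/b}/(em)$,
\item for every real $x$, there is an $i$ with $\{b^ix\}\in F_i$.
\end{itemize}
\end{lemma}
\begin{proof}
For $u\ge0$, let $d_u(x)=\lfloor b\{b^ux\}\rfloor$. These are the base $b$ digits of $\{x\}$. Define
\[
F_i=\{y\in[0,1):d_0(y)<b-i\ \text{ and }\ d_u(y)\ge b-i-u\ \text{ for }1\le u\le m\}\,.
\]
This set depends on $m+1$ digits, which gives the bound on the number of intervals. At most $i+u$ values are allowed for $d_u(y)$ when $u\ge1$. With $\alpha=1-i/b$, we get
\[
|F_i|\le\alpha\left(1-\alpha+\frac mb\right)^m\le\alpha e^{-\alpha m}e^{m^2/b}\le\frac{e^{m^2/b}}{em}\,.
\]

Now let $x$ be real. The inequality $d_i(x)<b-i$ holds for $i=0$ and fails for all $i\ge b$. Let $i$ be the largest index for which it holds. Since $d_u(\{b^ix\})=d_{i+u}(x)$, we have $\{b^ix\}\in F_i$.
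\end{proof}

We now share the work of covering each $F_i$ among the many speeds $b^i/r$.

\begin{lemma}\label{lem:cover}
Fix $\rho>1$. For all large $M$, there is an $(M,\rho)$-lacunary cover of width at most
\[
\left(1+O\left(\frac{1}{\sqrt{\log M}}\right)\right)\frac{\log\rho}{2e\,M\log M}\,.
\]
\end{lemma}
\begin{proof}
Let
\[
b=\left\lceil e^{\sqrt{\log M}}\right\rceil\qquad\text{and}\qquad m=\left\lfloor\frac{\log M}{\log b}\right\rfloor-3\,,
\]
so that $b^{m+3}\le M$. Define $r_0=b$ and $r_{l+1}=\lceil\rho r_l\rceil$, and let $R$ be the set of those $r_l$ that are at most $b^2/\rho$. We have $r_l\le\rho^l(b+1/(\rho-1))\le2b\rho^l$ when $M$ is large. Hence
\begin{equation}\label{eq:R}
|R|\ge\frac{\log(b/(2\rho))}{\log\rho}\qquad\text{and}\qquad m|R|\ge\left(1-O\left(\frac1{\sqrt{\log M}}\right)\right)\frac{\log M}{\log\rho}\,.
\end{equation}
Define $\delta$ by
\begin{equation}\label{eq:delta}
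2\delta\bigl(|R|(M-b^2)-M\bigr)=\frac{e^{m^2/b}}{em}\,.
\end{equation}
The quantities $1/|R|$, $b^2/M$ and $m^2/b$ are all $O(1/\sqrt{\log M})$. So \eqref{eq:R} shows that $\delta$ satisfies the bound in the statement.

Let $F_0,\ldots,F_{b-1}$ be given by Lemma~\ref{lem:digits}, and fix $i$. For each $r\in R$, take $\lfloor M/r\rfloor$ closed segments of length $2r\delta$. By \eqref{eq:delta}, their total length is at least
\[
2\delta|R|(M-b^2)\ge|F_i|+2\delta M\,.
\]
Lay these segments end to end along the first interval of $F_i$ until it is covered, then along the second one, and so on. At most $2b^2\delta$ of length is wasted on each interval, so the total waste is at most $2\delta b^{m+3}\le2\delta M$. We therefore cover all of $F_i$ before running out of segments.

Apply Lemma~\ref{lem:slow} with $a=b^i$ to each segment used. For each $r\in R$, this gives at most $r\lfloor M/r\rfloor\le M$ runners of speed $b^i/r$. One of these runners is within distance $\delta$ of $\mathbb{Z}$ whenever $\{b^ix\}\in F_i$. By Lemma~\ref{lem:digits}, the runners obtained for all $i$ form a cover of width $\delta$.

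For fixed $i$, the speeds $b^i/r$ with $r\in R$ lie in $[\rho b^{i-2},b^{i-1}]$, and consecutive ones have ratio at least $\rho$. So the speeds coming from any two different pairs $(i,r)$ differ by a factor of at least $\rho$. Each is used at most $M$ times, so the cover is $(M,\rho)$-lacunary.
\end{proof}

\section{Proof of the asymptotic formula}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:transfer}, it suffices to estimate $\delta^*(M,\rho)$. Lemma~\ref{lem:cover} gives the upper bound. For the lower bound, take
\[
\eta=\frac1{\log M}\,,\qquad
\delta=\left(1-\frac1{\sqrt{\log M}}\right)\frac{\log\rho}{2eM\log M}\,,\qquad
l=\left\lceil\frac{\log(2/(\eta^2\delta))}{\log\rho}\right\rceil,
\]
and $h=M(l+1)$. Any nondecreasing $(M,\rho)$-lacunary list satisfies
\begin{equation}\label{eq:growth}
a_{i+h}\ge\rho^la_i\ge\frac{2a_i}{\eta^2\delta}\,.
\end{equation}
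Since $(l+1)\log\rho=\log M+O(\log\log M)$, we have
\[
2e(1+\eta)^2\delta h=\left(1-\frac1{\sqrt{\log M}}\right)\left(1+O\left(\frac{\log\log M}{\log M}\right)\right)\le1
\]
for large $M$. By Lemma~\ref{lem:local}, every $(M,\rho)$-lacunary cover has width at least $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\delta'(M)$ be the infimum of $\kappa(V)$ over the sets considered in (i). These include the $(M,2)$-lacunary sets, so $\delta'(M)\le\delta(M,2)$. An interval $[x,2^lx)$ meets at most $l+1$ dyadic intervals, so all these sets satisfy \eqref{eq:growth} with $\rho=2$. The lower bound above thus holds for their finite subsets, and by compactness for the sets themselves. Hence $\delta'(M)\sim1/(2eM\log_2M)$. As $\delta'$ is nonincreasing, (i) follows.

For the first claim of (ii), add to $V$ a $(1,\rho)$-lacunary set that contains a multiple of every positive integer. The union is $(M+1,\rho)$-lacunary, so Theorem~\ref{thm:main} gives a time $t$ at which it misses an arc of the required length centered at $0$. The added speeds force $t$ to be irrational. For the second claim, take the set given by Theorem~\ref{thm:transfer}.
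\end{proof}

\section{The cases of small and large ratios}\label{sec:ratios}

For $0<\varepsilon\le1/2$, the theorem of Peres and Schlag gives $\delta(M,1+\varepsilon)\ge c\varepsilon/(M\log(M/\varepsilon))$. The next result shows that this is the right order as soon as $M\ge\varepsilon^{-\eta}$ for a fixed $\eta>0$. It also rules out a bound of order $\varepsilon/M$ whenever $M$ tends to infinity, however slowly compared with $1/\varepsilon$.

\begin{theorem}\label{thm:small}
There is an absolute constant $C$ such that for all $M\ge2$ and $0<\varepsilon\le1/2$,
\[
\delta(M,1+\varepsilon)\le\frac{C\varepsilon}{M\log M}\,.
\]
\end{theorem}
\begin{proof}
The set $\{1,\ldots,\lfloor1/\varepsilon\rfloor\}$ is $(1,1+\varepsilon)$-lacunary and has loneliness at most $\varepsilon$, so we may assume that $M\ge12$. Let $I\ge1$ be the largest power of two with $4^I\le M/3$, and let $L$ be a multiple of $4^I$ in $[M/6,M/3]$. Put $n=\lfloor1/(2\varepsilon)\rfloor$ and $\delta=1/(LIn)$. Then $\delta=O(\varepsilon/(M\log M))$. By Dirichlet's theorem, every real $x$ satisfies $\|qx\|\le L\delta$ for some integer $1\le q\le In$.

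Write each integer $1\le u<I$ as $u=2^s+c$ with $0\le c<2^s$, and let
\[
Q_u=\{q\in\mathbb{Z}:2^sn<q\le2^{s+1}n,\ q\equiv c\pmod{2^s}\}\,.
\]
Together with $Q_0=\{1,\ldots,n\}$, these sets partition $\{1,\ldots,In\}$. In each of them, consecutive elements have ratio at least $1+1/(2n)\ge1+\varepsilon$. Let $r(q)=1$ for $q\in Q_0$, and $r(q)=2^{s+u}$ for $q\in Q_u$ with $u\ge1$. Note that $r(q)$ divides $L$.

For each $q$, cut $[-L\delta,L\delta]$ into $L/r(q)$ intervals of length $2r(q)\delta$, and apply Lemma~\ref{lem:slow} with $a=q$ and $r=r(q)$. We obtain a cover of width $\delta$, in which $q$ contributes $L$ runners of speed $q/r(q)$.

For $u\ge1$, the speeds coming from $Q_u$ lie in $(2^{-u}n,2^{1-u}n]$. An interval $[y,(1+\varepsilon)y)$ meets at most two of these ranges. Taking $Q_0$ into account, it contains $q/r(q)$ for at most three values of $q$. Since $3L\le M$, the cover is $(M,1+\varepsilon)$-lacunary, and Theorem~\ref{thm:transfer} applies.
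\end{proof}

When $\rho$ is very large, the runners form well separated groups of size at most $M$. One might expect each group to behave as an independent instance of the lonely runner conjecture, which would suggest the value $1/(M+1)$. The true value is the one given by the union bound.

\begin{theorem}\label{thm:large}
For all $M\ge1$ and $\rho>1$, we have $\delta(M,\rho)\le1/(2M)$. For fixed $M$, $\delta(M,\rho)$ tends to $1/(2M)$ as $\rho\to\infty$.
\end{theorem}
\begin{proof}
The runners $(1,i/M)$, $0\le i<M$, form a cover of width $1/(2M)$. The first claim follows from Theorem~\ref{thm:transfer}.

Let $0<\delta<1/(2M)$. Choose $\eta\in(0,1/2]$ with $2(\delta+\eta)(1+\eta)M<1$, and suppose that $\rho\ge\eta^{-2M}$. Take a finite $(M,\rho)$-lacunary list of runners sorted by speed, and cut it wherever two consecutive speeds have ratio at least $\eta^{-2}$. Each resulting group has at most $M$ runners.

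Consider a group with smallest speed $a$ and largest speed $a'$, and an interval $J$ of length at least $1/(\eta a)$. By \eqref{eq:period}, at some time in $J$ all runners of the group are at distance at least $\delta+\eta$ from $\mathbb{Z}$. So $J$ has a subinterval of length $\eta/a'$ on which they all stay at distance at least $\delta$. This subinterval is long enough to repeat the argument with the next group. By induction, the list is not a cover of width less than $\delta$.
\end{proof}

\section{Reducing the number of runners}\label{sec:finite}

By compactness, finite subsets of the set in Theorem~\ref{thm:transfer} have loneliness arbitrarily close to $\delta(M,\rho)$, but they may be very large. Far fewer runners suffice if we give up the constant. The idea is to design each group so that it works for a large set of times $t$.

\begin{theorem}\label{thm:finite}
There is an absolute constant $C$ such that for all integers $M\ge2$ and $2M\le k\le M^2$, there is an $(M,2)$-lacunary set $V$ of at most $k$ positive integers with
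\[
\kappa(V)\le\frac{C}{M\log(k/M)}\,.
\]
\end{theorem}

In particular, for fixed $\eta>0$ and $k\ge M^{1+\eta}$, the smallest loneliness of an $(M,2)$-lacunary set of at most $k$ speeds has order $1/(M\log M)$.

\begin{proof}
All implied constants are absolute. If $k/M$ is bounded, we can take $V=\{1,\ldots,M\}$. So assume that $k/M$, and hence $M$, is large. Let
\[
I=\left\lfloor\tfrac13\log(k/M)\right\rfloor,\qquad n=\lfloor M/C_1\rfloor\,,\qquad N=In\,,
\]
where the absolute constant $C_1\ge1$ is chosen below. Then $2^I\le M^{1/4}\le n$. We construct $V$ with $\kappa(V)\le4/N$.

The first group of speeds is
\[
W=\{2^uq:0\le u<I,\ un<q\le(u+1)n\}\,.
\]
Each speed with index $u+1$ is more than twice each speed with index $u$, so $W$ is $(n,2)$-lacunary.

Fix a time $t$ such that $\|tw\|>1/N$ for all $w\in W$. By Dirichlet's theorem, there are coprime integers $p,q$ with $1\le q\le N$ such that $\beta=qt-p$ satisfies $|\beta|\le1/N$. Our assumption on $t$ implies that
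\[
q>n\qquad\text{and}\qquad|\beta|>2^{-I}/N\,.
\]
Let $D$, $n_1$ and $n_2$ be the smallest powers of two that are at least $q/(N|\beta|)$, $N/q$ and $q$ respectively. Then $n_2\le D$. Define
\[
J=\{lD+u:0\le l<n_1,\ 0\le u<n_2\}\,.
\]
The elements of $J$ are at most $4/|\beta|+2N\le6\cdot2^IN$.

We first check that the points $jt$, $j\in J$, are evenly spread modulo $1$. For $j=lD+u$, we have
\[
jt=\frac{jp}q+l\,\frac{D\beta}q+\frac{u\beta}q\,.
\]
For fixed $l$, the first term takes every value in $\frac1q\mathbb{Z}/\mathbb{Z}$ once or twice. The second term runs through a progression whose step $\sigma=D|\beta|/q$ satisfies $1/N\le\sigma<2/N$ and $1/q\le n_1\sigma<4/q$. The last term is at most $2/N$ in absolute value. It follows that
\begin{enumerate}[label=(\alph*)]
\item every point of $\mathbb{R}/\mathbb{Z}$ is within distance $4/N$ of $jt$ for some $j\in J$,
\item every arc of length $\ell\ge1/N$ contains $jt$ for $O(\ell N)$ values of $j\in J$.
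\end{enumerate}
For (b), it is enough to consider $\ell=1/N$, and then there are $O(1)$ possibilities for $jp$ modulo $q$ and for $l$.

A second application of Dirichlet's theorem gives integers $p',q'$ with $1\le q'\le N/(I2^I)$ such that $\beta'=q't-p'$ satisfies $|\beta'|\le I2^I/N$. Let $\gamma$ be an integer multiple of $1/(6I4^IN)$ nearest to $\beta'$. Then
\begin{equation}\label{eq:round}
2^Ij\,|\gamma-\beta'|\le1/I\qquad\text{for all }j\in J\,.
\end{equation}
For $0\le i<I$, define
\[
J_i=\{j\in J:\|2^{I-i}j\gamma+i/I\|\le6/I\}\,.
\]
By \eqref{eq:round}, each $j\in J_i$ satisfies $\|2^{I-i}q'jt+i/I\|\le7/I$. This confines $jt$ to a union of arcs of total length $14/I$, each of length at least $14/N$. By (b), $|J_i|=O(N/I)=O(n)$, with a constant that does not depend on $C_1$. We choose $C_1$ so that $|J_i|\le M/2$.

We claim that for every positive integer $X$, the group
\[
\{2^iX+j:0\le i<I,\ j\in J_i\}
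\]
contains a speed $v$ with $\|tv\|\le4/N$. Choose $i$ with $\|2^Iq'Xt-i/I\|\le1/I$. By (a), there is $j\in J$ with $\|2^iXt+jt\|\le4/N$. Multiplying by the integer $2^{I-i}q'\le N/I$ gives
\[
\|2^Iq'Xt+2^{I-i}j\beta'\|\le4/I\,.
\]
Together with the choice of $i$ and \eqref{eq:round}, this shows that $j\in J_i$, which proves the claim.

The sets $J_i$ depend on $t$ only through $(D,n_1,n_2,\gamma)$. Each of $D$, $n_1$ and $n_2$ is a power of two with $O(I)$ possible values, and $\gamma$ has $O(I^28^I)$ possible values. Let $V$ consist of $W$ and of one group for each quadruple that arises from some $t$. Then $\kappa(V)\le4/N$, and since $I$ is large,
\[
|V|=O(I^68^IM)\le e^{3I}M\le k\,.
\]
It remains to choose the integers $X$. We take them larger than $6\cdot2^IN$, and each at least twice as large as all speeds in the earlier groups. An interval $[y,2y)$ then meets at most one group. In a group other than $W$, the speeds with index $i$ lie in $[2^iX,2^{i+1}X)$, so the interval contains speeds with at most two different indices. Hence $V$ is $(M,2)$-lacunary.
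\end{proof}

\section{Remaining questions}

Our examples use speeds whose ratios are extremely close to $1$, so they leave open whether $\delta(1,1+\varepsilon)$ has order $\varepsilon$. Theorem~\ref{thm:transfer} does apply to $M=1$. It shows that a counterexample may be sought among runners with real speeds and arbitrary starting positions. On the other side, Theorem~\ref{thm:small} shows that a proof would have to use the ratios of nearby terms, and not only the average growth of the sequence.

Katznelson~\cite{Katznelson} used lower bounds on $\kappa(V)$ to color the graph on $\mathbb{Z}$ in which two integers are adjacent when their distance lies in $V$. For $(M,2)$-lacunary sets, Theorem~\ref{thm:main} shows that coloring $z$ according to the position of $tz$ among equal arcs of the circle needs $(2e+o(1))M\log_2M$ colors in the worst case. We do not know whether other colorings can use only $O(M)$ colors.

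Finally, we do not know whether Theorem~\ref{thm:finite} has the right order when $k/M$ tends to infinity more slowly than every power of $M$.

\end{document}
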